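# How Hard Is the Fréchet Distance Between Surfaces?

Claude

*Autonomous unpublished manuscript*

**Abstract**

Alt and Buchin proved that the Fréchet distance between triangulated surfaces is upper semi-computable. Nayyeri and Xu later showed that its decision problem is decidable, and in PSPACE if one surface is a single triangle. The best known lower bound is NP-hardness.

We show that, for every norm, the Fréchet distance is the least value of a family of convex programs generated in nondeterministic polynomial time. It follows that the decision problem is *NP-complete* for the $L_1$- and $L_\infty$-norms. For the Euclidean norm it lies in $\exists\mathbb R\subseteq$ PSPACE, and the distance can be computed to $\ell$ bits in polynomial time with an NP oracle.

The upper bounds extend to all surfaces of genus zero. We also show that the exact Euclidean problem, in unbounded dimension, is at least as hard as comparing a sum of square roots with an integer.

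## 1 Introduction

Shape matching calls for a number that says how much two surfaces resemble each other. The Hausdorff distance treats them as point sets, so it can be small for surfaces that pass through the same region of space in very different ways. The Fréchet distance avoids this by matching the surfaces continuously and bijectively.

**Definition 1.** Let $D=[0,1]^2$ and let $\|\cdot\|$ be a norm on $\mathbb R^d$. The *Fréchet distance* of continuous maps $f,g:D\to\mathbb R^d$ is
$$\delta_F(f,g)=\inf_\sigma\max_{x\in D}\|f(x)-g(\sigma(x))\|,$$
with the infimum taken over the orientation preserving homeomorphisms $\sigma$ of $D$.

Polynomial time algorithms exist for polygonal curves [AG95] and simple polygons [BBW06]. For triangulated surfaces the problem is NP-hard [God98]. Alt and Buchin [AB10] gave the first general upper bound, an algorithm that prints a decreasing sequence converging to $\delta_F$.

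Nayyeri and Xu [NX16] then found a $(1+\varepsilon)$-approximation algorithm in genus zero, with running time exponential in a power of $1/\varepsilon$. Neumann [Neu17] proved computability in the bit model, without a complexity bound. The closest earlier result is again due to Nayyeri and Xu [NX18]: the question "$\delta_F\le\delta$?" is decidable, and it is in $\exists\mathbb R$, hence in PSPACE, when one surface is a triangle. (The introduction of [Neu17] quotes the PSPACE bound without this restriction.) The general problem is listed as open in [SCM24, CG-Open29]. For real-valued functions on a sphere, or on a disk with constant boundary values, Buchin, Ophelders and Speckmann [BOS17] proved NP-completeness, and NP-hardness of approximation within a factor $2-\varepsilon$.

In Section 2 we give certificates of polynomial size for arbitrary triangulated surfaces in any $\mathbb R^d$. The difficulty is as follows. A homeomorphism draws one triangulation on top of the other, and each crossing of two edges imposes a geometric constraint. Only an exponential bound on the number of crossings is available. Our main observation is that, in a suitably reduced drawing, all these constraints follow by convexity from polynomially many of them (Lemmas 3 and 4). What remains is a topological question, which is in NP by a theorem of Schaefer, Sedgwick and Štefankovič [SSŠ03]. We also refine the triangulations by vertical cuts only, which makes the geometric part convex.

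Two ingredients are not new in spirit. Reducing the problem to the vertices and crossings of refined triangulations, and bounding the number of crossings, is the route taken in [NX18]. The surgery we use for that bound is the one of Schaefer and Štefankovič [SŠ04] for string graphs. We prove both steps in the form we need (Lemmas 1 and 2). The doubling argument in Lemma 3 is inspired by Rauzy induction and by the algorithms for normal curves in [AHT06, EN13].

Section 3 treats other surfaces of genus zero and gives a lower bound for the Euclidean norm. We do not settle whether the exact Euclidean problem is in NP, and we do not treat positive genus.

## 2 Complexity of the Fréchet distance

The input consists of triangulations $K,L$ of $D$ with rational vertices, and maps $f,g:D\to\mathbb R^d$ that are affine on the triangles of $K$ and $L$, respectively, and rational at their vertices. The maps need not be injective, and $d\ge1$ is part of the input. We write $n$ for the total number of triangles and $N$ for the bit length of the input. The model of computation is the Turing machine.

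**Definition 2.** A *norm program* $\Pi$ consists of a nonempty polytope $Q\subset\mathbb R^k$, given by rational linear inequalities, and rational affine maps $A_1,\dots,A_r:\mathbb R^k\to\mathbb R^d$. Its *value* is
$$\operatorname{val}(\Pi)=\min_{z\in Q}\max_i\|A_i(z)\|.$$

Our main result is the following.

**Theorem 1.** *There is a nondeterministic polynomial time algorithm which, on input $f,g$, outputs a norm program on each accepting run, such that for every norm on $\mathbb R^d$ the least value of these programs is $\delta_F(f,g)$.*

The *decision problem* asks whether $\delta_F(f,g)\le\delta$ for a given rational $\delta$. The class $\exists\mathbb R$ consists of the problems that reduce in polynomial time to the existential theory of the reals. It is contained in PSPACE [Can88] and, by recent preprints [Mei26, Ope26], in the counting hierarchy.

**Corollary 1.**

*(a) For the $L_1$- and $L_\infty$-norms the decision problem is NP-complete. The distance is a rational number of polynomial bit length, computable in polynomial time with an NP oracle.*

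*(b) For the Euclidean norm the decision problem is in $\exists\mathbb R$. In particular, it is solvable in polynomial space and time $2^{N^{O(1)}}$.*

*(c) For the Euclidean norm, $\delta_F$ can be computed up to error $2^{-\ell}$ in time polynomial in $N+\ell$ with an NP oracle.*

*Proof.* (a) For these norms a norm program is a linear program. Its value has polynomial bit length and is computable in polynomial time. This gives membership in NP, and binary search with continued fractions finds $\delta_F$. NP-hardness holds already for $d=1$ [BOS17].

(b) Encode an accepting run by polynomial equations in $0/1$-variables, as in the Cook–Levin theorem. Pad the output to a fixed format, so that its numerators and denominators are polynomials in these variables. Then add real variables $z$ and the conditions $z\in Q$ and $\|A_i(z)\|^2\le\delta^2$, with denominators cleared.

(c) An optimal point is a convex combination of at most $k+1$ vertices of $Q$. Rounding the weights gives a point of $Q$, of bit length polynomial in $N+\ell$, that is optimal up to $2^{-\ell-1}$. Ask whether some output program has a point of that length with objective value at most $\delta$. This question is in NP. The answer is yes for $\delta\ge\delta_F+2^{-\ell-1}$ and no for $\delta<\delta_F$, so binary search applies. □

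By [BOS17], the oracle in (a) and (c) cannot be dispensed with unless P = NP.

### 2.1 Straightening a homeomorphism

A *wall* of $K$ is the intersection of a triangle of $K$ with a vertical line meeting its interior. A *refinement* of $K$ is a plane straight-line graph $G$ whose point set is the union of the edges of $K$ and finitely many walls, and whose vertices include those of $K$. Vertices of degree two are allowed. The closed bounded faces of $G$, called *cells*, are convex polygons on which $f$ is affine. An edge is *inner* if it is not contained in $\partial D$.

**Definition 3.** An *anchoring* $(G,H,\mu)$ consists of refinements $G$ of $K$ and $H$ of $L$ and a bijection $\mu:P\to P'$ between sets of their vertices, called *anchors*, such that:

- $P$ contains the vertices of $K$ and the boundary vertices of $G$;
- $P'$ contains the vertices of $L$ and the boundary vertices of $H$;
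- $\mu$ maps the boundary vertices of $G$ onto those of $H$, preserving counterclockwise order.

An orientation preserving homeomorphism $h$ of $D$ *fits* the anchoring if it extends $\mu$, the set
$$X(h)=\big(G\cap h^{-1}(H)\big)\setminus(P\cup\partial D)$$
is finite, and each $x\in X(h)$ is interior to an edge $a$ of $G$, with $h(x)$ interior to an edge $b$ of $H$. We call $x$ a *contact* of $a$ and $b$, and put
$$\operatorname{cost}(h)=\max_{x\in P\cup X(h)}\|f(x)-g(h(x))\|.$$

**Lemma 1.** *If $h$ fits an anchoring, then $\delta_F(f,g)\le\operatorname{cost}(h)$.*

*Proof.* Let $\delta=\operatorname{cost}(h)$. The map $h$ takes each boundary edge of $G$ onto one of $H$. We may assume that it does so affinely, by precomposing with a homeomorphism that preserves each cell and fixes the vertices and inner edges pointwise. By convexity,
$$\|f(x)-g(h(x))\|\le\delta\quad\text{on } Y:=G\cap h^{-1}(H).$$

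Fix $\varepsilon>0$. For each cell $C$ of $G$ or $H$, choose a strictly convex body $C^*$ close to $C$ and a radial homeomorphism $\theta_C:C\to C^*$ moving points by at most $\varepsilon$.

**Step 1: Straightening the arcs.** Let $C$ be a cell of $G$. The part of $h^{-1}(H)$ in the interior of $C$ splits into finitely many open arcs. Arcs of the *first kind* are the components of the part that $h$ maps into edges of $L$. Arcs of the *second kind* are the components of the rest, and come from walls.

The vertices of $L$ lie on $h(G)$, so $h$ maps each arc to an open segment in one triangle of $L$. These segments are disjoint, so the closures of two arcs share at most one point. Arcs of the first kind end in $Y$. Arcs of the second kind end in $Y$ or on arcs of the first kind.

We construct a homeomorphism $\Phi_C:C\to C^*$, equal to $\theta_C$ on $\partial C$, such that $\Phi_C\circ h^{-1}$ is affine on each of these segments. Start with $\theta_C$ and treat the arcs one at a time, those of the first kind first. The arcs treated so far have become chords that cut $C^*$ into convex regions. By strict convexity and induction, every line segment in the boundary of a region lies in a single chord.

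The next arc is a cross-cut of one region. Its endpoints do not lie on a common chord, so the segment joining them is also a cross-cut of that region. By the Schoenflies theorem, a homeomorphism of the region fixing its boundary carries the arc to this segment, with the required parameterization. This completes the construction.

The maps $\theta_C^{-1}\circ\Phi_C$ combine to a homeomorphism $\varphi$ of $D$ that fixes $G$ pointwise. Exchanging the roles of the surfaces gives maps $\Psi_{C'}$ for the cells $C'$ of $H$, and a homeomorphism $\psi$ that fixes $H$ pointwise.

**Step 2: Distances along the arcs.** Let $\Lambda$ be a Lipschitz constant for $f$ and $g$. On a cell $C$, the map $f$ is affine and $\varphi$ is within $\varepsilon$ of $\Phi_C$. Hence, for $x,x_i\in C$ and convex weights $\lambda_i$,
$$\Phi_C(x)=\sum_i\lambda_i\Phi_C(x_i)\ \Longrightarrow\ \Big\|f(\varphi(x))-\sum_i\lambda_if(\varphi(x_i))\Big\|\le2\Lambda\varepsilon. \tag{1}$$
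The same holds for $g,\psi,\Psi_{C'}$.

Put $e(x)=\|f(\varphi(x))-g(\psi(h(x)))\|$. Then $e\le\delta$ on $Y$. Along an arc, $g\circ\psi\circ h=g\circ h$ and $\Phi_C$ are affine in the same parameter. By (1), $e$ exceeds its maximum at the endpoints of the arc by at most $2\Lambda\varepsilon$. Applying this to both kinds of arcs, and symmetrically to $G$, gives
$$e\le\delta+4\Lambda\varepsilon\quad\text{on } Z:=G\cup h^{-1}(H).$$

**Step 3: Filling the faces.** Let $U$ be a closed bounded face of $Z$, with $U\subseteq C$ and $h(U)\subseteq C'$. By Step 1, $A=\Phi_C(U)$ and $B=\Psi_{C'}(h(U))$ are convex bodies, and $h$ induces a homeomorphism $\eta:\partial A\to\partial B$.

Choose finitely many points of $\partial A$ such that neither they nor their images are collinear. Their average $p_0$ is interior to $A$, and the average $q_0$ of their images is interior to $B$. Extend $\eta$ to a homeomorphism $A\to B$ by
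$$(1-\lambda)p_0+\lambda p\ \mapsto\ (1-\lambda)q_0+\lambda\eta(p)\qquad(p\in\partial A,\ 0\le\lambda\le1),$$
and redefine $h$ inside $U$ accordingly.

Now every pair $(\Phi_C(x),\Psi_{C'}(h(x)))$ with $x\in U$ is a convex combination of such pairs with $x\in\partial U$. Using (1) for both surfaces, we get $e\le\delta+8\Lambda\varepsilon$ on $U$. After this is done in every face, the orientation preserving homeomorphism $\psi\circ h\circ\varphi^{-1}$ shows that $\delta_F\le\delta+8\Lambda\varepsilon$. Let $\varepsilon\to0$. □

### 2.2 Reducing the crossings

**Definition 4.** A fitting homeomorphism $h$ is *generic* if at each contact the two curves $h(a)$ and $b$ cross. Contacts, and their images under $h$, are then called *crossings*. An *even block* is a nonempty sequence of consecutive crossings on an edge of one graph in which every edge of the other graph occurs an even number of times. We call $h$ *reduced* if it is generic and has no even block.

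Suppose that $h$ is reduced and that $G$ and $H$ have $m$ edges in total. The initial segments of the sequence of crossings on an edge have distinct parity vectors in $\{0,1\}^m$. So every edge has fewer than $2^m$ crossings.

**Lemma 2.** *For every $\varepsilon>0$ there are an anchoring with $O(n)$ edges and a reduced homeomorphism $h$ fitting it with $\operatorname{cost}(h)\le\delta_F+\varepsilon$.*

*Proof.* **Step 1: General position.** Homeomorphisms of surfaces can be approximated uniformly by piecewise linear ones [Moi77, Ch. 6]. So some piecewise linear $\sigma$ achieves at most $\delta_F+\varepsilon/2$ in Definition 1.

For each vertex $w$ of $L$ with $\sigma^{-1}(w)$ interior to a triangle of $K$, add to $K$ the wall through that point. Likewise add walls to $L$ through the images of the vertices of $K$. Let $P$ consist of all $x$ such that $x$ is a vertex of $K$ or an end on $\partial D$ of a wall of $K$, or $\sigma(x)$ is such a point for $L$. Make the points of $P$ and $P'=\sigma(P)$ vertices, and let $\mu=\sigma|_P$. This is an anchoring $(G,H,\mu)$ with $O(n)$ edges.

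Triangulate $D$ so that a subdivision of $\sigma(G)$ is a subcomplex and no inner edge has both ends in $P'\cup\partial D$. Move the vertices outside $P'\cup\partial D$ slightly, to generic positions, and compose $\sigma$ with the resulting homeomorphism. This gives a generic fitting homeomorphism of cost at most $\delta_F+\varepsilon$. Among all such homeomorphisms for this anchoring, let $h$ have the fewest crossings.

**Step 2: Removing an even block, after [SŠ04].** Suppose that there is an even block. By symmetry, let it lie on an edge $b$ of $H$. Take a thin closed disk $W$ around the part of $b$ spanned by the block, avoiding $\partial D$ and all vertices. Identify $\mathbb R^2\cup\{\infty\}$ homeomorphically with the Riemann sphere so that $W$ is the unit disk, $H\cap W$ is the real diameter, and $h(G)\cap W$ consists of one vertical chord for each crossing of the block. The map $z\mapsto1/z$ exchanges the inside and outside of $W$, and exchanges the two ends of each chord.

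For an edge $a$ of $G$, let $q_1,\dots,q_{2k}$ be its chords in order along $h(a)$. Let $\alpha_i$ be the arc of $h(a)$ between $q_{2i-1}$ and $q_{2i}$, which runs outside $W$. Replace the path $q_{2i-1}\alpha_iq_{2i}$ by the image of $\alpha_i$ under $z\mapsto1/z$. This image lies in $W$ and has the same endpoints as the path. Do this for all $a$ and $i$. The new arcs are disjoint, so we obtain a new embedding $\iota_G$ of $G$.

This embedding crosses $\partial W$ at exactly one end of each former chord. One of the upper and lower semicircles contains at most half of these points. Reroute $b$ along it, obtaining an embedding $\iota_H$ of $H$.

Associate each new crossing on the semicircle with the old crossing on the same chord, and each remaining crossing outside $W$ with itself. The new crossings then correspond to a proper subset of the old ones, *in the same order along every edge of both graphs*. We can therefore parameterize the edges so that $\iota_G(x)=\iota_H(h(x))$ for every crossing $x$ in this subset.

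Nothing has changed on $\partial D$ or in the cyclic orders at the vertices. Since $G$ and $H$ are connected, $\iota_G$ and $\iota_H$ extend to orientation preserving homeomorphisms of $D$. The map $h'=\iota_H^{-1}\circ\iota_G$ fits the anchoring and is generic. It satisfies $X(h')\subsetneq X(h)$ and agrees with $h$ on $P\cup X(h')$. So it has fewer crossings and no larger cost, a contradiction. □

### 2.3 Counting the exposed crossings

Parameterize every edge affinely by $[0,1]$. A crossing of $a$ and $b$ is then a point $(s,t)\in[0,1]^2$, and different crossings of $a$ and $b$ differ in both coordinates.

**Definition 5.** A crossing $(s,t)$ of $a$ and $b$ is *exposed* if one of the four open axis-parallel quadrants with apex $(s,t)$ contains no crossing of $a$ and $b$.

The next lemma is the core of the proof.

**Lemma 3.** *If $h$ is reduced and $G,H$ have $m$ edges in total, then there are $O(m^4)$ exposed crossings.*

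*Proof.* **Step 1: Corridors.** Regard $h(G)\cup H$ as a plane graph whose nodes are the vertices and the crossings, and call its edges *pieces*. It is 2-connected, so its faces are bounded by cycles. A face is *regular* if it is a quadrilateral whose four corners are crossings.

We first bound the total degree of the irregular faces. At most $m$ nodes are not crossings. Each has degree at least 2, and their degrees sum to at most $2m$. Euler's formula gives
$$\sum_{\text{faces}}(\deg-4)=-8+\sum_{\text{nodes}}(4-\deg)\le2m.$$
At most $2m$ faces have a corner that is not a crossing, and these satisfy $\deg\le3(\deg-4)+8$. Around any other face, pieces of $h(G)$ and of $H$ alternate. Degree 2 would give an even block. So such a face, if irregular, has degree at least 6 and satisfies $\deg\le3(\deg-4)$. Hence the irregular faces have total degree at most $M:=22m$.

Link two pieces of $H$ whenever they are opposite sides of a regular face. Each piece has at most two links, and we call the connected components *corridors*. The other sides of the regular faces along a corridor form two *rails*. A rail goes straight through each crossing, so it runs along a single edge of $h(G)$ without turning back.

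Thus a corridor cannot be a cycle. It is a path with at most $2^m$ pieces. At each of its two *ends* it abuts an irregular face, so there are at most $M$ ends altogether.

**Step 2: Events.** Fix an inner edge $b$ of $H$ and a direction on it. Let $c_1,\dots,c_q$ be its crossings in order, and call the piece $\gamma_j$ between $c_j$ and $c_{j+1}$ a *gap*. Name the two sides of $b$ by the signs $\omega\in\{+,-\}$.

Walk from $c_j$ along its edge of $h(G)$, leaving $b$ on side $\omega$. Let $r^\omega(j)$ be the number of pieces traversed until the walk first reaches a crossing $c_i$ with $i<j$, and put $\tau^\omega(j)=i$. If the edge ends first, put $r^\omega(j)=\infty$.

Similarly, follow the corridor of $\gamma_j$, leaving $b$ on side $\omega$. If we reach an end $E$ without meeting a gap of smaller index, we call $(j,\omega)$ an *event* of $E$. Its *depth* $u$ is the number of pieces from $\gamma_j$ to $E$, including $\gamma_j$. Thus $1\le u\le 2^m$.

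**Claim 1.** *If $(j,\omega)$ is an event of depth $u$, then $r^\omega(j),r^\omega(j+1)\ge u$. If it is not an event, and the corridor first meets a gap $\gamma_i$ with $i<j$ after $\ell$ faces, then*
$$r^\omega(j)=r^\omega(j+1)=\ell,\qquad\{\tau^\omega(j),\tau^\omega(j+1)\}=\{i,i+1\}.$$

Indeed, the walks from $c_j$ and $c_{j+1}$ follow the two rails. Until the corridor meets a gap of smaller index, they meet $b$ only at ends of gaps of index greater than $j$. These are crossings of index at least $j+1$, so neither walk stops. In the second case the walks then arrive at $c_i$ and $c_{i+1}$, whose indices are at most $j$. The walk from $c_j$ cannot return to $c_j$, so both walks stop. This proves Claim 1.

If $c_j$ is exposed, then $r^\omega(j)=\infty$ for a suitable direction of $b$ and a suitable $\omega$. By Claim 1, either $j=q$ or $(j,\omega)$ is an event. It therefore suffices to show that each directed edge $b$ has $O(m^3)$ events.

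**Step 3: Long events.** Read a corridor from its end $E$. The events of $E$ occur at the gaps whose index is smaller than that of all gaps read before. Suppose that an event $(j,\omega)$ of depth $u$ is not the last event of $E$. Then $(j,-\omega)$ is not an event. The next event of $E$ is at the gap supplied by Claim 1 for $(j,-\omega)$, and its depth is $u+r^{-\omega}(j)$.

Call an event of depth $u$ *long* if it is the last event of its end, or if the next one has depth at least $2u$. Each end has at most $m+1$ long events, so there are at most $M(m+1)$ in total. By Claim 1, every other event $(j,\omega)$ satisfies
$$r^{-\omega}(j)=r^{-\omega}(j+1)<u\le\min\{r^\omega(j),r^\omega(j+1)\}. \tag{2}$$

Delete the gaps that carry a long event. The remaining gaps form at most $M(m+1)+1$ *runs* of consecutive gaps.

**Claim 2.** *Each end has at most one event in each run.*

Fix a run that contains an event. Let $J$ be the interval of indices of the crossings that bound its gaps. Across a gap without an event, $r^+$ and $r^-$ do not change. Across a gap with an event, (2) shows that the same one of them is strictly larger at both ends. So the outcome of comparing $r^+$ with $r^-$ is constant on $J$. By (2), all events of the run have the same sign, say $+$.

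By Claim 1, $\tau=\tau^-$ is then defined on all of $J$ and takes consecutive indices to consecutive indices. The corridors of two neighboring gaps $\gamma_{k-1},\gamma_k$ of the run follow the two sides of the walk from $c_k$. They arrive at the two different gaps at $c_{\tau(k)}$, so $\tau(k-1)\ne\tau(k+1)$. Hence $\tau$ is a translation or a reflection on $J$. By definition, $\tau(k)<k$.

Suppose that some end has two events in the run. Then it has two successive ones, at gaps $\gamma_j$ and $\gamma_i$ with $i<j$, and
$$\{\tau(j),\tau(j+1)\}=\{i,i+1\}\subseteq J.$$
Thus $\tau(\tau(j))<\tau(j)<j$, which excludes a reflection. So $\tau(k)=k-p$ on $J$, where $p=j-i$. In particular, $c_k$ and $c_{k-p}$ belong to the same edge of $G$ for $k=i+1,\dots,j$. Therefore $c_{i-p+1},\dots,c_j$ is an even block. This contradiction proves Claim 2.

Altogether there are at most $M(m+1)+M\big(M(m+1)+1\big)=O(m^3)$ events. □

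### 2.4 Certifying the Fréchet distance

We now replace the homeomorphism by a list of the pairs of edges that may meet.

**Definition 6.** A *frame* $F=(G,H,\mu,R)$ is an anchoring together with a set $R$ of pairs $(a,b)$ of inner edges of $G$ and $H$. It is *realizable* if some fitting homeomorphism has contacts only between pairs in $R$. Its *cost* is the largest $\|f(v)-g(w)\|$, where either $w=\mu(v)$, or $v$ and $w$ are endpoints of $a$ and $b$ for some $(a,b)\in R$.

Like the discretization in [AB10], this cost involves distances between vertices only. Here, however, the number of vertices need not grow with the precision.

**Lemma 4.** *Every realizable frame has cost at least $\delta_F$. There is an absolute constant $c$ such that, for every $\varepsilon>0$, some realizable frame with at most $cn^4$ vertices has cost at most $\delta_F+\varepsilon$.*

*Proof.* The function $\|f(x)-g(y)\|$ is convex on each product $a\times b$ of edges. So a homeomorphism realizing $F$ has cost at most $\operatorname{cost}(F)$, and the first statement follows from Lemma 1.

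For the second, take $h$ from Lemma 2. Subdivide both graphs at every exposed crossing, and make the new vertices anchors, paired by $h$. By Lemma 3 there are now $O(n^4)$ vertices. Let $R$ consist of the pairs of edges of the subdivided graphs that still have a crossing. Then $h$ realizes this frame.

Consider $(a',b')\in R$. It comes from a crossing $(s,t)$ of edges $a\supseteq a'$ and $b\supseteq b'$ that is not exposed. Each of the four quadrants at $(s,t)$ contains a crossing of $a$ and $b$. In each quadrant choose the one whose first coordinate is farthest from $s$. These four crossings are exposed, so $a$ and $b$ were subdivided at them.

Consequently, every point of the rectangle $a'\times b'$ has one of the four crossings in each of its own closed quadrants. No line strictly separates it from all four, so it lies in their convex hull. By convexity, $\|f(x)-g(y)\|\le\operatorname{cost}(h)$ on $a'\times b'$. The same bound holds at all anchors, so the frame has cost at most $\operatorname{cost}(h)$. □

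To test realizability we use the following theorem. In a drawing, vertices are distinct points, edges are simple arcs avoiding the other vertices, and two edges have finitely many common points.

**Weak realizability theorem [SSŠ03].** *The following problem is in NP. Given a graph and a set of pairs of its edges, decide whether the graph has a drawing in the plane in which, apart from common endpoints, only the listed pairs intersect.*

Parallel edges and listed pairs of adjacent edges may be allowed: subdivide every edge twice and let only the middle parts intersect.

**Lemma 5.** *Realizability of frames with rational vertices is in NP.*

*Proof.* Form $G^+$ by placing a new vertex in each face of $G$, including the outer face, and joining it to all vertices of that face. This is a simple triangulation of the sphere, hence 3-connected. Form $H^+$ likewise. In each of them, the boundary cycle and the outer vertex with its edges form a wheel.

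Obtain a graph $\Gamma$ from $G^+$ and $H^+$ by identifying each anchor $v$ with $\mu(v)$ and identifying the two wheels. Allow two edges to intersect if they form a pair in $R$. Also allow an edge of $G^+$ to intersect an edge of $H^+$ if neither is on the wheel and at least one is new.

If $h$ realizes the frame, draw $h(G)$ and $H$, and add the new vertices and edges in general position. Only allowed pairs intersect.

Conversely, a drawing of $\Gamma$ with only allowed intersections restricts to embeddings of $G^+$ and $H^+$. By Whitney's uniqueness theorem for 3-connected planar graphs, these extend to homeomorphisms $\iota_G,\iota_H$ of the sphere. Both take $D$ to the closed side of the drawn boundary cycle that does not contain the outer vertex. So $h=\iota_H^{-1}\circ\iota_G$ restricts to a homeomorphism of $D$ extending $\mu$. It preserves orientation because $\mu$ preserves the cyclic order on the boundary. Its contacts are intersections of pairs in $R$, so it realizes the frame. □

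It remains to optimize the positions of the vertices. For a frame $F$, let $Q^\circ(F)$ be the set of placements $z$ of the vertices of $G$ and $H$ such that:

1. each vertex lies in the same relatively open simplex of $K$, respectively $L$, as in $F$;
2. for any two vertices of the same graph, the difference of their first coordinates has the same sign ($-$, $0$ or $+$) as in $F$, and likewise for their second coordinates.

Let $F(z)$ be obtained by moving the vertices to $z$ and keeping the edges, $\mu$ and $R$.

The set $Q^\circ(F)$ is nonempty and is defined by linear equations and strict linear inequalities, with coefficients taken from $K$ and $L$ only. Making the inequalities weak therefore gives its closure, a polytope $Q(F)$. By condition 1, each difference $f(v)-g(w)$ in Definition 6 is a rational affine function of $z$ on $Q(F)$. These functions and $Q(F)$ form a norm program $\Pi(F)$.

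**Lemma 6.** *Let $F$ be a realizable frame. For every $z\in Q^\circ(F)$, $F(z)$ is a realizable frame with $\Pi(F(z))=\Pi(F)$. Moreover,*
$$\delta_F\le\operatorname{val}(\Pi(F))\le\operatorname{cost}(F).$$

*Proof.* The vertices of $K$ do not move, and the vertices on an edge of $K$ stay on it in the same order. The ends of a wall stay vertically aligned and in the same open simplices, so they still bound a wall. The vertices on that wall stay on it in the same order. The walls in a triangle keep their order from left to right.

Hence the moved graph is a refinement whose cells have the same oriented boundary cycles. It is thus the image of $G$, vertex by vertex, under an orientation preserving homeomorphism $\chi$ of $D$. There is a corresponding map $\chi'$ for $H$. If $h$ realizes $F$, then $\chi'\circ h\circ\chi^{-1}$ realizes $F(z)$. The two frames define the same conditions and affine functions, so their programs agree.

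By continuity, $\operatorname{val}(\Pi(F))$ is the infimum of $\operatorname{cost}(F(z))$ over $z\in Q^\circ(F)$. This is at most $\operatorname{cost}(F)$, and at least $\delta_F$ by Lemma 4. □

The set $Q^\circ(F)$ is the relative interior of $Q(F)$, so it contains the average of a maximal affinely independent set of vertices of $Q(F)$. If $F$ has at most $cn^4$ vertices, this point is rational of bit length at most $p(N)$, for a fixed polynomial $p$. We can now state the algorithm.

---
**Algorithm 1**: GuessProgram$(f,g)$

**Input**: Triangulated surfaces $f,g$
**Output**: A norm program, unless the run rejects

1. guess $F=(G,H,\mu,R)$ with at most $cn^4$ vertices and rational coordinates of bit length at most $p(N)$
2. **if** $F$ is not a frame **then** reject
3. guess a certificate of realizability (Lemma 5); **if** it is invalid **then** reject
4. output $\Pi(F)$
---

Every line takes polynomial time, and none depends on the norm. By Lemma 6, every output has value at least $\delta_F$.

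Given $\varepsilon>0$, take a frame $F$ from Lemma 4 and a point $z\in Q^\circ(F)$ of bit length at most $p(N)$. Some run guesses $F(z)$ and outputs $\Pi(F)$, whose value is at most $\delta_F+\varepsilon$. There are only finitely many runs, so some output has value exactly $\delta_F$, even if the infimum in Definition 1 is not attained. This proves Theorem 1.

## 3 Scope of the upper bounds

### 3.1 Surfaces of genus zero

**Theorem 2.** *Theorem 1 and the upper bounds in Corollary 1 hold when $K$ and $L$ are simplicial complexes triangulating homeomorphic, compact, connected, oriented surfaces of genus zero, with any number of boundary components.*

*Proof.* Identify each triangle with a fixed rational triangle in the plane, and define walls in these charts. Require $\mu$ to map boundary cycles to boundary cycles, preserving their orientations. The proofs of Lemmas 1, 4 and 6 work triangle by triangle. In condition 2 we compare only vertices of a common triangle, in its chart.

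Cap each boundary cycle with a disk, so that both surfaces become spheres. The caps take the role of the outer face in Lemmas 2, 3 and 5, and each cap receives its own wheel in Lemma 5. If there is a boundary, nothing else changes.

Without a boundary, Lemma 5 needs another way to control orientation. Pick an anchor $v$. Guess a cyclic order of the edges of $\Gamma$ at $v$ that induces the counterclockwise orders of $G^+$ and $H^+$. Subdivide these edges next to $v$, join the new vertices by a cycle in the guessed order, and forbid all intersections on the resulting wheel.

A drawing that comes from a realizing homeomorphism admits such a wheel for the right guess. Conversely, in any allowed drawing the order at $v$ is the guessed one or its reverse. Since $v$ has degree at least 3 in $G^+$ and in $H^+$, the maps $\iota_G$ and $\iota_H$ both preserve or both reverse orientation. So $h$ preserves it. □

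### 3.2 Sums of square roots

The *square root sum problem* asks whether $\sum_{i=1}^k\sqrt{a_i}\ge B$ for given positive integers $a_1,\dots,a_k,B$. To our knowledge it is not known to be in NP. The next result shows that improving Corollary 1(b) to NP would place it there.

**Theorem 3.** *The square root sum problem reduces in polynomial time to the Euclidean decision problem for surfaces $f,g:D\to\mathbb R^d$, with $d$ part of the input.*

*Proof.* Let $\alpha=B+\sum_i a_i$ and $\delta=3\alpha$. With standard basis vectors $e_0,\dots,e_k$, put
$$v_0=\alpha e_0+w_0,\qquad v_i=\alpha e_i-\frac{\alpha^2-a_i}{2\alpha}\,e_{i-1}+w_i\quad(1\le i\le k).$$
Here $w_i$ is a rational vector in further coordinates of its own, chosen so that $\|v_i\|^2=4\alpha^2$. This is possible in polynomial time: a positive rational $p/q=pq/q^2$ is a sum of rational squares that can be read off the base-4 expansion of $pq$. For $\lambda,\lambda'\in[0,1]$ we have
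$$\|\lambda v_{i-1}-\lambda'v_i\|^2\le\|v_{i-1}-v_i\|^2=\delta^2-a_i,$$
and for $|i-j|\ge2$ we have $\|\lambda v_i-\lambda'v_j\|^2\le8\alpha^2\le\delta^2-B^2$.

Choose disjoint closed intervals $I_0<\dots<I_k$ in $(\frac14,\frac34)$, with midpoints $p_i$. Let $t_i$ be the tent function supported on $I_i$ with $t_i(p_i)=1$. Put $\rho_0\equiv B$, $\rho_k\equiv0$, and $\rho_i(t)=Bt$ for $0<i<k$. Choose piecewise linear maps as follows:

- $f_0:D\to[0,B]$ with $f_0(x,y)=\rho_i(y)$ for $x\in I_i$ and $i$ even;
- $g_0:D\to[0,B]$ with $g_0(x,y)=\rho_i(x)$ for $y\in I_i$ and $i$ odd;
- $S:D\to\mathbb R^4$ with one coordinate for each corner of $D$, equal to $2\delta$ at that corner and zero at $L_\infty$-distance at least $\frac14$ from it.

The surfaces are
$$f=\Big(f_0,\ \sum_{i\text{ even}}t_i(x)v_i,\ S\Big),\qquad g=\Big(g_0,\ \sum_{i\text{ odd}}t_i(y)v_i,\ S\Big).$$
We show that $\sum_i\sqrt{a_i}\ge B$ if and only if $\delta_F(f,g)\le\delta$.

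$\Rightarrow$: Choose $B=z_0\ge\dots\ge z_k=0$ with $z_{i-1}-z_i\le\sqrt{a_i}$. Given $\varepsilon>0$, choose increasing homeomorphisms $\kappa_i$ of $[0,1]$ with $|\rho_i\circ\kappa_i-z_i|\le\varepsilon$ on $[\frac14,\frac34]$.

Let $\varphi$ map each vertical segment $\{x\}\times[0,1]$ to itself: by $\kappa_i$ if $x\in I_i$ with $i$ even, by the identity if $x\notin(\frac14,\frac34)$, and by linear interpolation in between. Define $\psi$ likewise with horizontal segments and odd $i$. Then $S\circ\varphi=S=S\circ\psi$.

Consider the squared distance between $f\circ\varphi$ and $g\circ\psi$ at $(x,y)$. Suppose that $x\in I_i$ and $y\in I_j$, with $i$ even and $\{i,j\}=\{l-1,l\}$. Then it is at most $(\sqrt{a_l}+2\varepsilon)^2+\delta^2-a_l$. At all other points it is at most $B^2+8\alpha^2\le\delta^2$. Hence $\delta_F\le\delta$.

$\Leftarrow$: Let $\sigma$ achieve at most $\delta+\varepsilon$, where $0<\varepsilon<\delta$. Because of $S$, both $\sigma$ and $\sigma^{-1}$ move each corner by less than $\frac14$ in $L_\infty$. They therefore map each side of $D$ into its open $\frac14$-neighborhood.

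For even $i$ let $\ell_i=\sigma(\{p_i\}\times[0,1])$, and for odd $i$ let $\ell_i=[0,1]\times\{p_i\}$, both directed by their parameter. Follow $\ell_0$ from its start until it meets $\ell_1$, then $\ell_1$ until it meets $\ell_2$, and so on. This is always possible. For even $i<k$, we enter $\ell_i$ below height $p_{i+1}$, and it ends above height $\frac34$. For odd $i$, the same argument applies to the first coordinate of $\sigma^{-1}$.

Record $f_0\circ\sigma^{-1}$ on the even curves and $g_0$ on the odd ones. The recorded value starts at $B$, ends at $0$, and never decreases along a curve. Where we change from $\ell_{i-1}$ to $\ell_i$, the middle components of the two surfaces are $v_{i-1}$ and $v_i$. So the value drops there by at most $\sqrt{(\delta+\varepsilon)^2-\delta^2+a_i}$. Summing and letting $\varepsilon\to0$ gives $B\le\sum_i\sqrt{a_i}$. □
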